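# Asymptotic completeness for N-body systems on asymptotically hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and results

This paper proves asymptotic completeness for any finite number of interacting quantum particles on an asymptotically hyperbolic manifold. A typical example is a system of electrons and nuclei on a convex cocompact hyperbolic three-manifold, with pair potentials $q_iq_j(\coth r-1)$. We show that for large times every state is a superposition of states in which some particles remain in an eigenstate, while the others travel to the conformal boundary in bound groups. We assume no symmetry, no non-trapping condition and no spectral property of any subsystem.

Let $(M,g)$ be asymptotically hyperbolic of dimension $n+1\ge2$. For masses $m_i>0$ consider, on $L^2(M^N)$,
$$H=\sum_{i=1}^N\Big(\frac1{2m_i}\big(-\Delta_i-\tfrac{n^2}4\big)+W_i(x_i)\Big)+\sum_{i<j}V_{ij}\big(d(x_i,x_j)\big).$$
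The potentials decay exponentially and may be singular, see (H1) and (H2) in Section 2.

A *cluster* is a nonempty set $C\subseteq\mathsf N=\{1,\dots,N\}$, and $H_C$ is the Hamiltonian of the particles in $C$. Let $1_r$ be the indicator function of the configurations of diameter at most $r$. The *moving bound states* of $C$ form the space
$$\mathcal M_C=\Big\{\psi\perp\mathcal H_{pp}(H_C):\ \lim_{r\to\infty}\sup_{t\ge0}\|(1-1_r)e^{-itH_C}\psi\|=0\Big\}.$$
An *arrangement* $a$ consists of a possibly empty set $S\subseteq\mathsf N$ and a partition of $\mathsf N\setminus S$ into clusters $C_1,\dots,C_k$, $k\ge0$. Put
$$H_a=H_S+\sum_jH_{C_j},\qquad\mathcal H_a=\mathcal H_{pp}(H_S)\otimes\mathcal M_{C_1}\otimes\dots\otimes\mathcal M_{C_k}.$$

**Theorem 1.1.** *Assume* (H1) *and* (H2). *Then $H$ has no singular continuous spectrum, and its set of eigenvalues has countable closure. For every arrangement the limit $\Omega_a=\text{s-}\lim_{t\to\infty}e^{itH}e^{-itH_a}$ exists on $\mathcal H_a$, and*
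$$L^2(M^N)=\bigoplus_a\operatorname{Ran}\Omega_a .$$

The statement for $t\to-\infty$ follows by complex conjugation. We also describe how each cluster moves. Let $(u,y)$ be geodesic coordinates near infinity, with $u$ radial.

**Theorem 1.2.** *The space $\mathcal M_C$ is the closed span of vectors $\psi$ such that*
$$\|e^{-itH_C}\psi-\mathcal J^*e^{-itE_\alpha(D_u)}v\|\to0\quad\text{for }t\to\infty .$$
*Here $v$ is a function of $(u,y)$, $E_\alpha$ is real-analytic with $E_\alpha'>0$, and $\mathcal J^*$, defined in* (6.1), *attaches a rapidly decaying internal state to the point $(u,y)$.*

**Example 1.3.** The theorems apply to convex cocompact hyperbolic manifolds and to smoothly conformally compact Einstein manifolds, and the metric may be changed arbitrarily on a compact set. Coulomb potentials $\coth r-1$ and Yukawa potentials of any sign and strength are allowed. The $W_i$ can describe fixed nuclei.

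In Euclidean space completeness is due to Sigal and Soffer [SS], with further proofs by Graf [Gr] and Yafaev [Y] and a long-range version by Dereziński [D1]. These proofs use the separation of the center of mass of each cluster. That separation fails already for two particles in constant nonzero curvature [ShS]. The energy of a cluster then becomes an unknown function of its momentum. The same difficulty arises for dispersive systems and for neutral clusters in a magnetic field, where the results of [D2], [Ge] and [GL] require conditions on the subsystems.

For one particle on our manifolds the theory is classical, see [MM], [FH], [P] and [IS]. Products of such manifolds, which correspond to non-interacting particles, are treated in [MV]. Geometric many-body problems of Euclidean type are studied in [V] and [Ca]. We know of no published completeness theorem for interacting particles on general asymptotically hyperbolic manifolds. Our proof needs the exponential decay in (H2); potentials with power decay are not covered.

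The mechanism is as follows. A classical cluster that has left the other particles can meet them again, but only if it is aimed with exponential precision. The uncertainty principle forbids such precision. The use of incompatible localizations to discard unstable classical orbits appears in [HS], and the exponential gain is related to the Kunze–Stein phenomenon [KS]. The argument has three parts.

I) In the model at infinity, an uncertainty inequality shows that the smallest horizontal momentum of a subsystem changes by a large factor only with small amplitude (Section 4).

II) An eigenfunction emits no cluster. Using I) and a division argument of the kind used by Agmon [A], we write this fact as an overdetermined system which is analytic in energy and momentum. It follows that the dispersion curves, embedded or not, are analytic and non-critical outside a countable set of energies (Section 8).

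III) We derive an inequality saying that at all other energies some cluster is in motion. This inequality is stable enough to pass from the model to $M$ (Section 9). The argument of Enss [E] then gives completeness (Section 10).

Section 2 lists the conditions and states the inequality of III). Section 3 contains preliminaries. The observables in the inequality are constructed in Sections 5 and 6, and Section 7 collects the lemmas common to the model and to $M$.

## 2. Technical conditions and outline of proof

**(H1)** $M$ is the interior of a compact connected manifold $\bar M$ with boundary. Outside a compact set it equals $(0,\infty)_u\times\partial\bar M$ with $g=du^2+e^{2u}h(e^{-u})$, where $h(x)$, $0\le x\le1$, is a smooth family of metrics on $\partial\bar M$.

Every asymptotically hyperbolic metric has this form [JS].

**(H2)** Let $\bar V(r)=r^{-\nu}e^{-4a_0r}$ for some $0\le\nu<2$ and $a_0>0$. The $V_{ij}\in C^1(0,\infty)$ are real, and $|V_{ij}|+r|V_{ij}'|\lesssim\bar V$. The $W_i$ are real, and $|W_i(x)|\lesssim\sum_k\bar V(d(x,o_k))$ for finitely many points $o_k$.

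Hamiltonians are defined as forms, and wave functions are treated as half-densities. We use the following notation.

- $\|\psi\|_1^2=\|\psi\|^2+\|\nabla\psi\|^2$, and $\|\cdot\|_{-1}$ is the dual norm.
- $\beta>0$ is a small exponent which may decrease from line to line.
- $F$ is smooth and nondecreasing, with $F=0$ on $(-\infty,0]$ and $F=1$ on $[1,\infty)$.
- $X$ is hyperbolic space, and $\mathsf H_C$ is the Hamiltonian of $C$ on $X$ without the $W_i$. We call it the model.

Inequalities of the form $\|A_0\psi\|\le\sum_k\|A_k\psi\|$ pass from fibers to direct integrals. They pass back to every fiber when the fibers are strongly continuous. We use this freely.

To each regular piece $\alpha$ of a dispersion curve, called a *band*, we attach bounded operators $B_{\alpha,L}$. They detect a cluster moving in that band at distance at least $L$ from the turning point of its orbit. For a finite family of bands, $B_L$ is the column of these operators.

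We say that $C$ has **property (P)** if there is a closed countable set $\tau_C$, bounded below, such that the following holds. For each compact $K\subset\mathbb R\setminus\tau_C$ there are a finite family of bands of subsets of $C$ and a constant $c_0$ such that, for every $L\ge1$ and some $c_L$,
$$\|\psi\|\le c_0\|B_L\psi\|+c_L\|(H_C-E)\psi\|,\qquad E\in K.\tag{2.1}$$
The same definition applies on $X$. It is essential that $c_0$ is independent of $L$.

**Proposition 2.1.** *Every cluster has property* (P), *both on $X$ and on $M$.*

This is proved by induction on the size of the cluster, first on $X$ and then on $M$.

## 3. Preliminaries

Write $X=\mathbb R_u\times\mathbb R^n_y$ with metric $du^2+e^{2u}dy^2$. Then $-\Delta-n^2/4=D_u^2+e^{-2u}\eta^2$, where $\eta=D_y$. Translations and orthogonal maps in $y$ are isometries, and so are the dilations $(u,y)\mapsto(u+s,e^{-s}y)$. We have $\cosh d=\cosh(u-u')+\frac12e^{u+u'}|y-y'|^2$. Hence $d\le r$ implies $|u-u'|\le r$ and $|y-y'|\le2e^{r-u}$.

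Computing a Hilbert–Schmidt norm gives
$$\|1(|y-y'|\le A)\,1(|\eta+\xi|\le B)\|\lesssim(AB)^{n/2}.\tag{3.1}$$
Since $\nu<2$, the Hölder and Sobolev inequalities give, on $X$ and on $M$, uniformly in $x'$,
$$\|\bar V(d)^{1/2}\psi\|\lesssim\|e^{-a_0d}\psi\|^\beta\|\psi\|_1^{1-\beta},\qquad d=d(\cdot,x').\tag{3.2}$$

**Lemma 3.1.** *If $\psi\in H^1(X)$ is supported in $\{|\eta+\xi|\le\epsilon(e^u+|\eta|)\}$, then $\|\bar V(d)^{1/2}\psi\|\lesssim\epsilon^\beta\|\psi\|_1$, uniformly in $x'$ and $\xi$.*

*Proof.* Let $\epsilon<1$ and $e^r=\epsilon^{-1/3}$. The part of $\psi$ with $|\eta|>e^{u+r}$ has norm at most $e^{-r}\|\psi\|_1$. The rest is supported in $|\eta+\xi|\le2\epsilon e^{u+r}$. By (3.1) at fixed $u$, its norm on $\{d\le r\}$ is $\lesssim\epsilon^{n/6}\|\psi\|$. Outside this ball $e^{-a_0d}\le e^{-a_0r}$. Now apply (3.2). ∎

Put $\eta_S=\sum_{k\in S}\eta_k$. We say that $S$ *separates* $i,j$ if it contains exactly one of them. Then $\eta_S=\pm(\eta_i+\xi)$, where $\xi$ depends only on $\eta_i+\eta_j$ and the other momenta. Fixing these and the $u_k$, $k\ne i$, makes $V_{ij}$ a one-particle potential. So Lemma 3.1 applies to $V_{ij}$ with $\eta_S$ in place of $\eta+\xi$. It uses only the kinetic energy of particle $i$, and it holds at each fixed total momentum.

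For a cluster $C$ choose a reference particle $*$, with position $(u,y)$, and put
$$z=\big(u_j-u,\ e^u(y_j-y)\big)_{j\ne*},\qquad\langle z\rangle=1+\log\sum_{i,j\in C}\cosh d(x_i,x_j).$$
The function $\langle z\rangle$ differs from the diameter by a bounded amount. In these coordinates $\zeta=D_y$ is the total momentum $\eta_C$, and $\mathsf H_C$ has fibers $\mathsf H_C(\zeta)$ on $\mathcal H_C^0=L^2(du\,dz)$. Let $\eta_*^0=\eta_*-\zeta$, and $\eta_j^0=\eta_j$ for $j\ne*$. Then
$$\mathsf H_C(\zeta)=\mathsf H_C(0)+(2m_*)^{-1}e^{-2u}(2\zeta\cdot\eta_*^0+\zeta^2).\tag{3.3}$$
All fibers with $\zeta\ne0$ are equivalent under isometries.

Dilations act on $\mathcal H_C^0$ as translations in $u$. Thus $\mathsf H_C(0)=h_C(p)$, where $p=D_u$ and $h_C(\lambda)$ is a polynomial family of forms on $L^2(dz)$. For $\psi$ supported where $\langle z\rangle\le r$ we have, with constants depending on $r$,
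$$\|\psi\|_1\simeq\|\psi\|+\|p\psi\|+\|e^{-u}\zeta\psi\|+\|\nabla_z\psi\|.\tag{3.4}$$

## 4. $\kappa$–locality

For $|C|\ge2$ let
$$\kappa=\kappa_C=\log\min_{\emptyset\ne S\subsetneq C}|\eta^0_S|=u+\gamma .$$
For $|C|=1$ let $\kappa=u$ and $\gamma=0$. The quantity $\gamma$ is a function of $w=(u_j-u,e^{-u}\eta_j)_{j\ne*}$. By (3.1),
$$\|1_r\,1(\gamma\le-s)\|\lesssim e^{n(r-s)/2}.\tag{4.1}$$
In the variables $(\kappa,w)$ dilations are translations in $\kappa$. The fibers of $\mathsf H_C(0)$ become $\tilde h_C(\lambda)=e^{-i\lambda\gamma}h_C(\lambda)e^{i\lambda\gamma}$. A tilde always refers to this picture.

On the full space $L^2(X^D)$ of a cluster $D$ we use instead
$$\mu=\log\min_{\emptyset\ne S\subseteq D}|\eta_S|,$$
which is also translated by dilations.

Consider a bounded operator between such spaces which intertwines the dilations. We call it *local* if its blocks between unit intervals of $\kappa$ (or $\mu$) at distance $s$ have norm $\lesssim e^{-\beta s}$. Equivalently, its fibers extend to a bounded holomorphic function of $\lambda$ in a strip around $\mathbb R$. Products of local operators are local.

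**Lemma 4.1.** *Let $i,j\in C$ and $s\ge0$. Let $\psi$ be supported in $\kappa\le k$ and $\psi'$ in $\kappa\ge k+s$. Then*
$$|\langle\psi,V_{ij}\psi'\rangle|\lesssim e^{-\beta s}\|\psi\|_1\|\psi'\|_1,$$
*where the first norm is taken in any fiber $\zeta$ and the second in the fiber $0$. The forms $\tilde h_C(\lambda)$ are holomorphic in a strip, and $(\mathsf H_C(0)+c)^{-1}$ is local for large $c$.*

*Proof.* If $S$ does not separate $i,j$, then $\eta_S^0$ commutes with $V_{ij}$. So we may assume that $|\eta_S^0|\ge e^{k+s}$ on the support of $\psi$ for all such proper nonempty $S$. For $s>0$, $\psi$ then splits into finitely many pieces, on each of which $|\eta^0_S|\le e^k$ for a separating $S$.

Insert a smooth partition of unity in $u_i$. Where $u_i\ge k+s/2-1$, apply Lemma 3.1 to these pieces. Where $u_i\le k+s/2+1$, we have $e^{-u_i}|\eta_i^0|\ge e^{s/2-1}$ on the support of $\psi'$. That part of $\psi'$ has norm $\lesssim e^{-s/2}\|\psi'\|_1$, and (3.2) applies. This proves the estimate.

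For $|C|\ge2$ the kinetic energy commutes with $\kappa$, so its fibers do not depend on $\lambda$. By the estimate, the fibers of the potentials are bounded holomorphic forms in a strip. By Cauchy's inequality, $\tilde h_C(\lambda)+c$ stays boundedly invertible in a thinner strip. The case $|C|=1$ is trivial. ∎

**Lemma 4.2.** *The operators $(\mathsf H_D+c)^{-1}$ and $f(\mathsf H_D)$ are local with respect to $\mu$, uniformly for $f$ in bounded subsets of $C_c^\infty(\mathbb R)$.*

*Proof.* Let $\epsilon\le\frac12$ and $\delta_k=e^s\epsilon^{|D|-k}$. Let $Q$ be the indicator of the set where $|\eta_S|\le\delta_{|S|}$ for some nonempty $S\subseteq D$. Then $Q=1$ for $\mu\le s+|D|\log\epsilon$, and $Q=0$ for $\mu>s$.

For a pair $i,j$ define $Q'$ in the same way, using only the sets that do not separate $i,j$. It commutes with $V_{ij}$. At a point where $Q\ne Q'$, some separating $S$ has $|\eta_S|\le\delta_{|S|}$. Say $j\notin S$. Then $S\cup\{j\}$ does not separate $i,j$, so $|\eta_S+\eta_j|>\delta_{|S|}/\epsilon$. Hence $|\eta_S|\le2\epsilon|\eta_j|$.

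Lemma 3.1 now shows that $[V_{ij},Q]=[V_{ij},Q-Q']$ has form norm $O(\epsilon^\beta)$. The kinetic energy commutes with $Q$. By the resolvent identity and the Helffer–Sjöstrand formula, the operators in the lemma commute with $Q$ up to $O(\epsilon^\beta)$. This gives locality. ∎

The proof also shows that the potentials are local as forms. As before, $\mathsf H_D$ therefore has self-adjoint fibers for all real $\lambda$, with norm continuous resolvents.

## 5. $B_L$ in the model

Let $C\subseteq\mathsf N$, $D=\mathsf N\setminus C$ (possibly empty), $\mathsf H=\mathsf H_{\mathsf N}$ and $\zeta=\eta_C$. Put
$$\ell=u-\log|\zeta|,\qquad\ell_\kappa=\kappa_C-\log|\zeta|,\qquad\chi=F(\ell_\kappa-1),\qquad F_L=F(\ell-L).$$
For one particle, $\ell$ is the variable used in [FH]. On the support of $\chi$ the form norms of the fibers $\zeta$ and $0$ are equivalent. What follows holds at each fixed value of $\eta_{\mathsf N}$, which must be nonzero if $D=\emptyset$.

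**Lemma 5.1.** *Let $Y=\chi\mathsf H-(\mathsf H_C(0)+\mathsf H_D)\chi$. There is $\beta_0>0$ such that for $\psi'$ supported in $s\le\ell_\kappa\le s+2$,*
$$|\langle\psi',Y\psi\rangle|\lesssim e^{-\beta_0|s|}\,\|(\mathsf H_C(0)+c)^{1/2}\psi'\|\,\|\psi\|_1 .$$

*Proof.* There are three kinds of terms.

The last term of (3.3), multiplied by $\chi$, carries a factor $O(e^{-\ell_\kappa})$ relative to the form norms.

The commutator $[\chi,\mathsf H_C(0)]$ is supported in $1\le\ell\le2$ if $|C|=1$. Otherwise it is the sum of $\chi V_{ij}(1-\chi)-(1-\chi)V_{ij}\chi$ over the pairs in $C$, and Lemma 4.1 applies.

It remains to treat $\chi V_{ij}$ with $i\in C$ and $j\in D$. Here $C$ separates $i,j$, and $|\eta_C|\le2e^{-s}(e^{u_i}+|\eta_i|)$ on the support of $\chi\psi'$. Apply Lemma 3.1. ∎

**Definition 5.2.** A *band* $\alpha$ of $C$ consists of the following.

1. A closed disc $U$ centered on $\mathbb R$, of radius less than $\beta_0$, a compact interval $I\subset\operatorname{int}U$, and $b\in C_c^\infty(\operatorname{int}I)$ with $0\le b\le1$.
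2. A function $E_\alpha$ which is holomorphic and injective near $U$ and real on $\mathbb R$.
3. Maps $\tilde\phi(\lambda)$ from $\mathbb C^m$ to the form domain, holomorphic near $U$. For real $\lambda$ they are isometries onto $\ker(\tilde h_C(\lambda)-E_\alpha(\lambda))$, and the induced action of $O(n)$ on $\mathbb C^m$ is independent of $\lambda$.

With $\phi=e^{i\lambda\gamma}\tilde\phi$, we also require that $\langle z\rangle^l\phi(\lambda)$ is smooth on $I$ in the form norm, for every $l$. The band is *outgoing* or *incoming* according as $\sigma=\operatorname{sgn}E_\alpha'$ is $+1$ or $-1$.

The operator $b(p)\phi(p)^*$ maps $L^2(X^C)$ to $L^2(X;\mathbb C^m)$. It is a convolution with a Schwartz kernel, whether its input is written in terms of $u$ or of $\kappa$. Define
$$B_{\alpha,L}=F_L\,b(p)\phi(p)^*,\qquad\mathcal J=b(p)\phi(p)^*\chi,\qquad\mathcal L=E_\alpha(p)+\mathsf H_D,$$
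where $\mathcal L$ acts on $\operatorname{Ran}1_I(p)$. Then
$$\|B_{\alpha,L}-F_L\mathcal J\|=O(L^{-\infty}).\tag{5.1}$$
The operator $B_{\alpha,L}$ is covariant under the isometries listed in Section 3. This has two consequences. First, (2.1) on $X$ is equivalent to (2.1) on any one fiber with nonzero total momentum. Second, if the reference particle of $\mathsf N$ is taken in $D$, then $B_{\alpha,L}$ acts only on the relative coordinates of $\mathsf N$. In particular it has strongly continuous fibers.

For $k\in I$ let $J\psi(k)=\tilde\phi(k)^*\widehat{\chi\psi}(k)$, with the Fourier transform taken in $\ell_\kappa$. Thus $bJ\psi$ is the Fourier transform of $\mathcal J\psi$ in $\ell$. Define $g(k)$ by
$$\langle v,g(k)\psi\rangle=(2\pi)^{-1/2}\langle e^{i\bar k\ell_\kappa}\tilde\phi(\bar k)v,Y\psi\rangle .$$
By Lemma 5.1, $g$ is holomorphic near $U$, $\|g(k)\psi\|\lesssim\|\psi\|_1$, and
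$$J\mathsf H\psi(k)=(E_\alpha(k)+\mathsf H_D)J\psi(k)+g(k)\psi.\tag{5.2}$$
Since $bg$ is smooth with compact support,
$$\|\langle\ell\rangle^l(\mathcal J\mathsf H-\mathcal L\mathcal J)\psi\|\lesssim\|\psi\|_1\quad\text{for all }l.\tag{5.3}$$

Finally let $j$ be a Lipschitz function on $X^C$ with values in the unit ball of a Hilbert space. Let $j'$ be its restriction to the diagonal. Then, for $L\ge1$,
$$\|B_{\alpha,L}\,j-j'B_{\alpha,L}\|\lesssim L\operatorname{Lip}(j).\tag{5.4}$$
Indeed, $|j-j'(u,y)|\lesssim\langle z\rangle\operatorname{Lip}(j)$, and the kernel of $b\phi^*$ decays rapidly in $\langle z\rangle$ and in the change of $u$. Moreover, $F_L$ is a $C_c^\infty$ function of $e^{L-u}\zeta$. It is therefore a rapidly weighted average of the shifts $y\mapsto y+e^{L-u}t$, which move points by at most $2L+2\log(2+|t|)$. The same description shows that the part of $B_{\alpha,L}$ which moves some particle by more than $2L+r$ has norm $O(r^{-\infty})$.

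## 6. $B_L$ on the manifold

Choose smooth $\varrho_\iota\ge0$ on $\partial\bar M$ with $\sum\varrho_\iota^2=1$, each supported in a compact convex subset of a chart. In such a chart let $A(y)=h(0,y)^{1/2}$. For a configuration of $C$ use the coordinates $(u,y)$ of the reference particle and
$$z=\big(u_j-u,\ e^uA(y)(y_j-y)\big)_{j\ne*}.$$
Fix a large $u_0$. Let $\Xi(u,z)$ be a smooth cutoff with bounded gradient. It is supported in $\{u\ge u_0,\ \langle z\rangle\le u/10\}$ and equals $1$ on $\{u\ge u_0+1,\ \langle z\rangle\le u/20\}$.

On $M$, a band means a band of the model together with an index $\iota$. We put
$$\ell=u-\log\langle D_y\rangle,\qquad\mathcal J=b(p)\phi(p)^*F(\ell)\,\Xi\varrho_\iota,\qquad B_{\alpha,L}=F_L\mathcal J,\qquad\mathcal L=E_\alpha(p)+H_D.\tag{6.1}$$

**Lemma 6.1.** *The bounds* (5.3) *and* (5.4) *hold on $M$. The operator $\langle z\rangle\mathcal J^*$ is bounded into the form domain of $H_C$, and for $i\in C$,*
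$$\sup_{x'\in M}\|e^{-a_0d(x_i,x')}\mathcal J^*\langle\ell\rangle\|<\infty.\tag{6.2}$$

*Proof.* Consider a configuration in the support of $\Xi\varrho_\iota$, and the ball of radius $3\langle z\rangle$ about its reference point. On this ball $e^{-u'}+|y'-y|\lesssim e^{-u/2}$. There $g$ agrees with the hyperbolic metric $du'^2+e^{2u'}|A(y)dy'|^2$ up to a relative error $O(e^{-u/2})$ in $C^1$. So the distances between the particles agree up to a factor $1+O(e^{-u/2})$. The bound on $rV_{ij}'$ controls the resulting change of the potentials.

Derivatives of $A$ enter the kinetic energy with a relative factor $O(e^{2\langle z\rangle-u})$, and $W_i=O(e^{-\beta u})$. Consequently, on this support, the form of $H_C$ equals the form (3.3) with $\zeta=A(y)^{-1}D_y$, up to a relative error $O(e^{-\beta u})$.

For a unit vector $v$ put $\Phi=F(\ell)\phi(p)b(p)v$, so that $\mathcal J^*v=\varrho_\iota\Xi\Phi$. Both $\Phi$ and $\langle z\rangle\Phi$ are bounded in the form norm of $\mathsf H_C(0)$. On their support $e^{-u}\langle D_y\rangle=e^{-\ell}\le1$. This proves the boundedness assertion.

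Now let $v$ be supported in $s\le\ell\le s+1$, with $|s|$ large. Up to $O(|s|^{-\infty})$ in the form norm, $\phi bv$ is supported in $\ell<0$ if $s<0$. If $s>0$ it is supported, to the same accuracy, in
$$\{u\ge\ell\ge s/2,\ \langle z\rangle\le s/100\}.$$
We may therefore assume the latter support. The vector $(H\mathcal J^*-\mathcal J^*\mathcal L)v$ consists of four kinds of terms, which we estimate in $\|\cdot\|_{-1}$.

- The error found above is $O(e^{-\beta s})$.
- The terms of (3.3) containing $\zeta$ are $O(e^{-s/2})$, once one factor $e^{-u}D_y$ is placed on $\varrho_\iota\Xi\Phi$.
- The commutators of $\mathsf H_C(0)$ with $\Xi$ and $F(\ell)$ vanish on the support.
- For $V_{ij}$ with $i\in C$ and $j\in D$, fix $x'=x_j$. If $d(x_i,x')\le s/100$, then $|y-y'|\lesssim e^{s/10-u}$, while $|D_y|\le e^{u-s/2}$. By (3.1), $\|e^{-a_0d(x_i,x')}\varrho_\iota\Xi\Phi\|\lesssim e^{-\beta s}$, and (3.2) applies.

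Summing over integers $s$ gives (5.3) and (6.2).

The proof of (5.4) carries over, for two reasons. The product of $[u_0,\infty)$ with a compact convex set is a Lipschitz retract of $X$, so $j'$ extends to $X$. For fixed $u$, $F_L$ is a function of $e^{L-u}D_y$ lying in a bounded subset of $C_c^\infty$. ∎

## 7. Three lemmas common to $X$ and $M$

In this section $H$ is either the Hamiltonian on $M$ or a fiber of $\mathsf H$ at fixed total momentum. On the zero fiber we use only bands of proper subsets.

**Lemma 7.1.** *For each band and $\sigma t\ge0$,*
$$\|F_L(\mathcal J\psi-e^{it\mathcal L}\mathcal Je^{-itH}\psi)\|\lesssim L^{-1}\|\psi\|_1.\tag{7.1}$$
*Moreover $F_Le^{it\mathcal L}\mathcal J\to0$ strongly for $\sigma t\to\infty$. In particular, eigenvectors of $H$ satisfy $\|B_{\alpha,L}\psi\|\lesssim L^{-1}\|\psi\|_1$.*

*Proof.* Take $b_1\in C_c^\infty(\operatorname{int}I)$ with $b_1b=b$. For $\sigma t\ge0$, the operator $e^{itE_\alpha(p)}b_1(p)$ moves toward negative $\ell$ with speed bounded below. Non-stationary phase gives
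$$\|F_Le^{it\mathcal L}b_1(p)\langle\ell\rangle^{-3}\|\lesssim(L+|t|)^{-2}.$$
This yields the strong convergence. With Duhamel's formula and (5.3) it yields (7.1). For an eigenvector, let $\sigma t\to\infty$ and use (5.1). ∎

Assume from now on that every proper subcluster of $\mathsf N$ has property (P). The set of *thresholds*
$$\mathcal T=\bigcup_{\emptyset\ne C\subsetneq\mathsf N}(\tau_C+\tau_{\mathsf N\setminus C})$$
is closed, countable and bounded below.

**Lemma 7.2.** *For each compact $K\subset\mathbb R\setminus\mathcal T$ there are $c_0$ and a finite family of bands of proper subsets with the following property. For every $L$ there are $r$ and $c_L$ such that*
$$\|\psi\|\le c_0\|B_L\psi\|+c_0\|1_r\psi\|+c_L\|(H-E)\psi\|,\qquad E\in K.\tag{7.2}$$

*Proof.* For $N=1$ we have $1_r=1$. Otherwise fix a splitting $\mathsf N=C\cup D$ and put $H'=H_C+H_D$. Choose $0<\delta\le1$ with $3\delta\le\operatorname{dist}(K,\mathcal T)$. Let $K_C$ be the set of points in a large bounded interval at distance at least $\delta$ from $\tau_C$, and define $K_D$ likewise.

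If $(e_1,e_2)$ is in the joint spectrum of $(H_C,H_D)$ and $|e_1+e_2-E|<\delta$, then $E-e_2\in K_C$ or $E-e_1\in K_D$. In the first case diagonalize $H_D$ and apply (2.1) for $C$ at energy $E-e_2$. In the second case exchange the roles. On a model fiber this is done at each fixed $\eta_C$. The remaining part of the joint spectrum has $|H'-E|\ge\delta$. We obtain
$$\|\psi\|\le c_1\|B_L\psi\|+c_L\|(H'-E)\psi\|_{-1},\tag{7.3}$$
with $c_1$ independent of $L$.

Next take a partition $1=j_0+\sum_Cj_C$ by nonnegative functions of the mutual distances, with Lipschitz constants $O(1/r)$. We require $j_0\le1_r$, and that $C$ is at distance at least $r/4N$ from its complement on $\operatorname{supp}j_C$. Then
$$\|(H'-E)j_C\psi\|_{-1}\le\|(H-E)\psi\|+O(1/r)\|\psi\|_1 .$$
By (5.4), $\|B_Lj_C\psi\|\le\|B_L\psi\|+O(L/r)\|\psi\|$. Apply (7.3) to each $j_C\psi$, sum, and take $r$ large. ∎

**Lemma 7.3.** *Exclude the zero fiber. Let $\tau^0\supseteq\mathcal T$ be closed, countable and bounded below. Suppose that each compact $K\subset\mathbb R\setminus\tau^0$ has a finite family of bands, with column $B'_L$, such that for all $r,L,\epsilon$,*
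$$\|1_r\psi\|\le\epsilon\|\psi\|+\|B'_L\psi\|+\|\Lambda\psi\|+c\|(H-E)\psi\|_{-1},\qquad E\in K.\tag{7.4}$$
*Here $c$ and $\Lambda$ may depend on $r,L,\epsilon$, and $\Lambda$ is compact from the form domain to $L^2$. Then* (P) *holds with $\tau=\tau^0\cup\{\text{eigenvalues of }H\}$. If $K\cap\tau=\emptyset$, one may take $\Lambda=0$.*

*Proof.* Insert (7.4) into (7.2) with $c_0\epsilon\le\frac12$. Take $L$ large and use Lemma 7.1. This gives $\|\psi\|\lesssim\|\Lambda\psi\|$ for all eigenvectors with eigenvalue in $K$. So $K$ contains finitely many eigenvalues, and $\tau$ is closed and countable.

If $K$ contains no eigenvalue, then for each $\epsilon$ there is $c$ with $\|\Lambda\psi\|\le\epsilon\|\psi\|+c\|(H-E)\psi\|_{-1}$ on $K$. Otherwise a violating sequence would have a nonzero weak limit point, which would be an eigenvector. This removes $\Lambda$, and (2.1) follows. ∎

## 8. Dispersion curves

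In this section all proper subclusters of $\mathsf N$ have property (P) on $X$. Let
$$Z=\{(\lambda,E):\ E\notin\mathcal T,\ E\text{ is an eigenvalue of }h_{\mathsf N}(\lambda)\}.$$

**Proposition 8.1.** *There is a closed countable set $\tau^0\supseteq\mathcal T$, bounded below, with the following property. For each compact $K\subset\mathbb R\setminus\tau^0$ there are finitely many bands of $\mathsf N$ such that every $(\lambda,E)\in Z$ with $E\in K$ satisfies $E_\alpha(\lambda)=E$ and $b(\lambda)=1$ for one of them.*

*Proof.* For $N=1$ we have $h(\lambda)=\lambda^2/2m_1$ and take $\tau^0=\{0\}$. Let $N\ge2$. We work on the zero fiber and write $\mathsf H=\mathsf H_{\mathsf N}(0)$, $R=(\mathsf H+c)^{-1}$ and $R_D=(\mathsf H_D+c)^{-1}$.

Fix $E_0\notin\mathcal T$, and take the bands given by Lemma 7.2 for a neighborhood of $E_0$. For a band of $C$ we identify $\mathcal H^0_{\mathsf N}$ with $\mathcal H_C^0\otimes L^2(X^D)$, where $\zeta=-\eta_D$. Dilations fix $\ell_\kappa$, so on the target of $J$ they act only on $L^2(X^D)$.

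*Step 1: the system.* Choose $f\in C_c^\infty$, supported in the interior of $E_0-E_\alpha(I)$ and equal to $1$ near $E_0-E_\alpha(\operatorname{supp}b)$. For $E$ near $E_0$ and $k\in I$ put
$$T_\alpha(E)\psi(k)=f(\mathsf H_D)JR\psi(k)+\frac1{2\pi i}\oint_{\partial U}\frac{f(\mathsf H_D)(E_\alpha(q)+\mathsf H_D-E)^{-1}g(q)R\psi}{q-k}\,dq .$$
The inverse is bounded on the support of $f$ because $E_\alpha$ is injective. Let $T(E)$ be the column formed by $(\mathsf H-E)R$ and all the $T_\alpha(E)$.

*Step 2: $T(E)$ is local, uniformly for complex $E$ near $E_0$.* We use $\kappa_{\mathsf N}$ on the source and $\mu$ on the target of $T_\alpha$.

First consider $J$. It commutes with $\mu$. The proper nonempty sets $S$ that contain all or none of $C$ give exactly the momenta entering $\mu$, up to sign. Hence $\kappa_{\mathsf N}\le\mu$. If $\mu-\kappa_{\mathsf N}>s>0$, then some $S$ with $\emptyset\ne S\cap C\ne C$ has $|\eta_S|\le e^{-s}|\zeta|$. For such $S$,
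$$\eta_S=e^{\ell_\kappa}|\zeta|\,\omega(w)+\xi,\qquad|\omega(w)|\ge1,$$
where $\xi$ depends only on the momenta of $D$. With $w$ and these momenta fixed, the condition confines $\ell_\kappa\ge1$ to a set of measure at most $2e^{-s}$. Also
$$|J^*v|^2\le\int_I|\tilde\phi(k;w)|^2dk\int_I|v(k)|^2dk$$
for all $\ell_\kappa$. Integrating gives $\|1(\mu-\kappa_{\mathsf N}>s)J^*\|\lesssim e^{-s/2}$. So $J$ is local.

Next, (5.2) gives
$$R_Dg(\cdot)R=R_DJ\mathsf HR-(E_\alpha+\mathsf H_D)R_DJR .$$
By Lemmas 4.1 and 4.2, the right side is local as a map into functions of $k\in I$. Take a matrix element of a block of $R_Dg(q)R$ at distance $s$, between unit vectors. It is holomorphic and bounded on a disc slightly larger than $U$, and it is $O(e^{-\beta s})$ in $L^2(I)$. Its derivative is bounded, so it is exponentially small uniformly on $I$. By the two-constants theorem it is $O(e^{-\beta s})$ on $U$, with a smaller $\beta$.

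Thus $R_Dg(q)R$ is local, uniformly on $U$. Lemma 4.2 handles the remaining factors. In particular the fibers $\tilde T(\lambda,E)$ are jointly holomorphic.

*Step 3: a lower bound.* Let $E$ be real. By (5.2),
$$b(1-f(\mathsf H_D))JR\psi=b(1-f(\mathsf H_D))(E_\alpha+\mathsf H_D-E)^{-1}\big(J(\mathsf H-E)R\psi-gR\psi\big).$$
The multiplier on the right is smooth and bounded. Combine this with the definition of $T_\alpha$. It follows that $bJR\psi$ is the sum of a vector of norm $\lesssim\|T(E)\psi\|$ and a compactly supported function of $k$ whose derivatives of every order are $O(\|\psi\|)$. With (5.1) we get
$$\|B_LR\psi\|\lesssim\|T(E)\psi\|+O(L^{-\infty})\|\psi\|.\tag{8.1}$$
Apply (7.2) to $R\psi$ with $L$ large, and use $\psi=(\mathsf H-E)R\psi+(E+c)R\psi$. For some $r$,
$$\|\psi\|\lesssim\|T(E)\psi\|+\|1_rR\psi\|.\tag{8.2}$$
Both bounds hold on every fiber $\lambda\in\mathbb R$. By (3.4), the fiber of $1_rR$ is compact and has norm $O(\langle\lambda\rangle^{-1})$.

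*Step 4: for real $(\lambda,E)$, $\ker\tilde T(\lambda,E)=\ker(\tilde h_{\mathsf N}(\lambda)-E)$.* One inclusion is given by the first component of $T$. For the other, let $\psi$ be an eigenvector and work in the fiber $\lambda$, where (5.2) persists by continuity. Put $v=R_DJR\psi$ and $v_1(q)=R_Dg(q)R\psi$. Represent the fiber of $\mathsf H_D$ as multiplication by $x$. Then
$$(E_\alpha(k)+x-E)\,v(k,x)=-v_1(k,x).$$
For almost every $x\in\operatorname{supp}f$, the function $v(\cdot,x)$ is in $L^2(I)$. Also $v_1(\cdot,x)$ is holomorphic near $U$, as one sees from the Taylor series of $v_1$.

The factor on the left has exactly one zero in $U$. This zero is simple and lies inside $I$. A simple pole is not square integrable, so $v(\cdot,x)$ extends holomorphically to $U$. Cauchy's formula for $v(\cdot,x)$ says precisely that $\tilde T_\alpha(\lambda,E)\psi=0$.

*Step 5: the curves.* By (8.2), $Z$ is bounded over compact sets of energies, and $0$ is not in the essential spectrum of $\tilde T^*\tilde T$. Near any $(\lambda_0,E_0)$, analytic perturbation theory [K] reduces $\tilde T^*\tilde T$ to a real-analytic finite matrix with the same kernel. Locally, $Z$ is the zero set of its determinant. This set contains no segment with constant $\lambda$, since each $h_{\mathsf N}(\lambda)$ has countably many eigenvalues.

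By Puiseux's theorem, in a small punctured neighborhood of $(\lambda_0,E_0)$ the set $Z$ is a finite disjoint union of analytic graphs $E(\lambda)$ ending at that point. Shrink the neighborhood. Then on each graph the rank of the matrix is constant, and either $E\equiv E_0$ or $E'$ never vanishes.

Call a point of $Z$ *regular* if near it $Z$ is one analytic graph with $E'\ne0$ and constant multiplicity. By compactness, the other points have only finitely many energies in each compact subset of $\mathbb R\setminus\mathcal T$. Let $\tau^0$ be the union of $\mathcal T$ and these energies.

At a regular point the eigenprojection is analytic in $\lambda$. Kato's transformation function [K, II.4.2] gives an analytic isometry $\tilde\phi(\lambda)$ onto its range. The transformation function commutes with $O(n)$, as Definition 5.2 requires. Applying the resolvent shows analyticity in the form norm. Only the weighted smoothness of $\phi$ remains.

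*Step 6: decay.* Use (7.2) with a large fixed $L_0$. Estimate $B_{L_0}\psi$ by (7.1) with $t=\sigma c'L$. If $c'$ is large, then $\|F_{L_0}e^{it\mathcal L}b_1(p)(1-F_L)\|\to0$ for $L\to\infty$. Also $\|e^{-it(\mathsf H-E)}\psi-\psi\|\le|t|\,\|(\mathsf H-E)\psi\|$. Hence, with fixed $r_0$ and uniformly for large $L$,
$$\|\psi\|\lesssim\|B_L\psi\|+L\|(\mathsf H-E)\psi\|+\|1_{r_0}\psi\|.\tag{8.3}$$
This holds on each fiber.

Let $\psi$ be a normalized eigenvector of $h_{\mathsf N}(\lambda)$ with eigenvalue near $E_0$, and put $\Theta(r)=\|(1-1_r)\psi\|$. Let $j$ be a function of $\langle z\rangle$ which is $0$ for diameter at most $r$ and $1$ for diameter at least $2r$. We may take its first and second derivatives $O(1/r)$.

Apply (8.3) to $j\psi$ with $L=\sqrt r$. The Caccioppoli inequality gives $\|(h_{\mathsf N}-E)j\psi\|\lesssim r^{-1}\Theta(r/2)$. By (8.1), $\|B_L\psi\|=O(r^{-\infty})$. To commute $B_L$ with $j$, use (5.4) on $(1-1_{r/2})\psi$ and the last sentence of Section 5 on $1_{r/2}\psi$. We find
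$$\Theta(2r)\lesssim r^{-1/2}\Theta(r/2)+O(r^{-\infty}).$$
Thus $\Theta(r)=O(r^{-\infty})$, uniformly in the eigenvector.

It follows that $\|1(|\gamma|>s)\psi\|=O(s^{-\infty})$. For $\gamma<-s$ use (4.1) with $r=s/2$, and for $\gamma>s$ use the kinetic energy. So the functions
$$\phi_s(\lambda)=1_s\,1(|\gamma|\le s)\,e^{i\lambda\gamma}\tilde\phi(\lambda)$$
approximate $\phi$ within $O(s^{-\infty})$. Their derivatives, weighted by $\langle z\rangle^l$, grow polynomially in $s$. By interpolation, every weighted derivative of $\phi_{2s}-\phi_s$ is $O(s^{-\infty})$. Hence $\langle z\rangle^l\phi$ is smooth in $L^2$. The identity $\phi=(E_\alpha+c)(h_{\mathsf N}+c)^{-1}\phi$ upgrades this to the form norm.

Each regular point therefore lies on a band with $b=1$ nearby. Compactness finishes the proof. ∎

## 9. Proof of Proposition 2.1

By induction and Lemma 7.3, it suffices to prove (7.4).

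### 9.1. The model

Take $\tau^0$ and the bands of Proposition 8.1. We first claim that for all $r,\epsilon$ there is $c$ such that, for all real $\lambda$ and $E\in K$,
$$\|1_r\psi\|\le\epsilon\|\psi\|+\|(b(\lambda)\phi(\lambda)^*\psi)_\alpha\|+c\|(h_{\mathsf N}(\lambda)-E)\psi\|_{-1}.\tag{9.1}$$
Otherwise there is a normalized violating sequence with $c\to\infty$. It is bounded in the form norm. By (3.4) its values of $\lambda$ are bounded, and a subsequence converges weakly, and strongly after multiplication by $1_r$. The limit $\psi$ is an eigenvector, and
$$\|1_r\psi\|\ge\epsilon+\|(b\phi^*\psi)_\alpha\|\ge\epsilon+\|\psi\|,$$
which is impossible.

Now fix a total momentum $\zeta\ne0$, and let $\theta=F(\ell_\kappa/s-1)$ with $s$ large. By Lemmas 5.1 and 4.1, the form $\theta\mathsf H(\zeta)-\mathsf H(0)\theta$ has norm $O(1/s)$. For $s\ge L+1$ we also have
$$\|b\phi^*\theta\psi\|\le\|B_{\alpha,L}\psi\|+O(1/s)\|\psi\| .$$
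Integrate (9.1) over $\lambda$, apply it to $\theta\psi$, and take $s$ large. This gives (7.4) with $\Lambda=1_r(1-\theta)$.

To see that $\Lambda$ is compact, split it according to $\ell\le s'$ or $\ell>s'$. The first part is compact by (3.4), since $e^{-u}|\zeta|\to\infty$ for $u\to-\infty$. On the second part $\gamma\le2s-s'$, so by (4.1) its norm tends to zero for $s'\to\infty$.

This proves (P) on $X$ for all clusters. Denote the exceptional sets by $\tau_C^X$. By Lemma 7.3, for $K$ disjoint from $\tau^X_{\mathsf N}$, the bound (7.4) holds on $L^2(X^N)$ with $\Lambda=0$.

### 9.2. The manifold

Let $\mathcal T$ be the threshold set on $M$, and put $\tau^0=\mathcal T\cup\tau^X_{\mathsf N}$. Use the bands of Section 9.1, with all indices $\iota$. Fix $r,L,\epsilon$.

We claim that there is $c$ with the following property. For each $\rho$, (7.4) holds with $\Lambda=0$ whenever $\psi$ is supported in a ball of radius $\rho$ in $M^N$ whose center is on the diagonal and sufficiently far out.

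Let $c$ be the model constant for $(r,L_1,\epsilon/3)$, with $L_1$ chosen below. Suppose the claim fails along normalized $\psi_k$, with energies $E_k\to E$ and centers $(u_k,y_k)$ such that $u_k\to\infty$ and $y_k\to y_\infty$. Then $\|\psi_k\|_1$ is bounded. Rescale by
$$(u,y)\mapsto\big(u-u_k,\ e^{u_k}A(y_\infty)(y-y_k)\big).$$
The metrics converge smoothly on compact sets to that of $X$, and the forms converge to that of $\mathsf H$. A subsequence of $\psi_k$ converges in $L^2$ to a unit vector $\psi$. We have
$$\|1_r\psi_k\|\to\|1_r\psi\|,\qquad\|(\mathsf H-E)\psi\|_{-1}\le\liminf\|(H-E_k)\psi_k\|_{-1}.$$

The rescaled operators (6.1) converge strongly. The frames belonging to different charts differ by an element of $O(n)$, which commutes with $b\phi^*$ up to a constant unitary matrix. Hence, for the band with index $\iota$,
$$\|B_{\alpha,L}\psi_k\|\to\varrho_\iota(y_\infty)\,\|F(\ell_\iota-L)\,b\phi^*F(\ell_\iota)\psi\|,\qquad\ell_\iota=u-\log|A_\iota\zeta| .$$
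The matrices $A_\iota$ and their inverses are bounded independently of $y_\infty$, so $\ell_\iota-\ell$ is bounded. We can therefore choose $L_1$, depending only on $L$ and $\epsilon$, so that the model observable satisfies
$$\|B'_{L_1}\psi\|\le\lim\|B'_L\psi_k\|+\epsilon/3 .$$
Here we used $\sum\varrho_\iota^2=1$. Then $\psi$ violates the model inequality, and the claim follows.

To pass to general $\psi$, let $\delta>0$. Choose $j=(j_0,j_1,\dots)$ with these properties:

- $\sum j_k^2\le1$, with equality for diameter at most $r$;
- $\operatorname{Lip}(j)\lesssim\delta$ as a map into $\ell^2$;
- $j_0$ has compact support, and every other $j_k$ is supported in a ball of radius $\rho(\delta)$ to which the claim applies.

For the construction, multiply three factors. The first is a slow cutoff in the diameter. The second is a quadratic partition in $u$ with supports $|\delta u-l|\le1$, $l\in\mathbb Z$. The third is, for each $l$, a quadratic partition of $\partial\bar M$ at scale $e^{-(l-2)/\delta}$. Collect everything with bounded $u$ into $j_0$.

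Apply the claim to each $j_k\psi$, $k\ge1$, and take $\ell^2$ norms in $k$. By (5.4), the commutator of $j$ with $B'_L$ is $O(L\delta)$. Its commutator with $H$ has form norm $O(\delta)$. Since $c$ is independent of $\delta$, small $\delta$ gives (7.4) with $2\epsilon$ and $\Lambda=j_0$. ∎

## 10. Proof of Theorems 1.1 and 1.2

For an outgoing band $\alpha$ of any $C\subseteq\mathsf N$, the limit
$$\Omega_\alpha=\text{s-}\lim_{t\to\infty}e^{itH}\mathcal J^*e^{-it\mathcal L}$$
exists. Indeed, take $v$ whose Fourier transform in $\ell$ is in $C_c^\infty(\operatorname{int}I)$, with values in the form domain of $H_D$. By (5.3), the derivative of $e^{itH}\mathcal J^*e^{-it\mathcal L}v$ is integrable in $\|\cdot\|_{-1}$. The vector itself is bounded in $\|\cdot\|_1$ by Lemma 6.1, so it converges in $L^2$. Since $\mathcal L$ is absolutely continuous, $\operatorname{Ran}\Omega_\alpha\subseteq\mathcal H_{ac}(H)$.

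Let $\mathcal N$ be the orthogonal complement of all these ranges. It reduces $H$. Fix $E\notin\tau_{\mathsf N}$. Let $\psi\in\mathcal N$ have spectral support in $[E-\delta,E+\delta]$, where $\delta\le1$, and put $\psi(s)=e^{-isH}\psi$.

For an outgoing band, $e^{it\mathcal L}\mathcal Je^{-itH}\psi(s)$ tends weakly to $\Omega_\alpha^*\psi(s)=0$. So (7.1) gives $\|B_{\alpha,L}\psi(s)\|\lesssim L^{-1}\|\psi\|$. For an incoming band, apply (7.1) to $\psi(s)$ with $t=-s$. Since $F_Le^{-is\mathcal L}\mathcal J\psi\to0$, the same bound holds in the limit $s\to\infty$. Now (2.1) gives
$$\|\psi\|\le\big(O(L^{-1})+c_L\delta\big)\|\psi\| .$$
Choosing first $L$ and then $\delta$ forces $\psi=0$.

The spectrum of $H$ on $\mathcal N$ thus lies in the countable set $\tau_{\mathsf N}$. Hence
$$L^2(M^N)=\mathcal H_{pp}(H)\oplus\overline{\textstyle\sum_\alpha\operatorname{Ran}\Omega_\alpha},\tag{10.1}$$
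which proves the spectral assertions of Theorem 1.1.

For an outgoing band of $C$, let $\omega_\alpha$ be the operator $\Omega_\alpha$ for the system $C$ alone. Let $\mathcal M'_C$ be the closed span of the ranges of the $\omega_\alpha$. By Lemma 6.1, $\mathcal M_C'\subseteq\mathcal M_C$, and
$$\sup_{x'}\|e^{-a_0d(x_i,x')}e^{-itH_C}\psi\|\to0\quad\text{for }\psi\in\mathcal M'_C,\ i\in C.\tag{10.2}$$
The vector $e^{-it(H_C+H_D)}(\omega_\alpha\otimes1)v$ is asymptotic to $\mathcal J^*e^{-it\mathcal L}v$. Therefore $e^{itH}e^{-it(H_C+H_D)}$ converges strongly on $\mathcal M'_C\otimes L^2(M^D)$, and the range of the limit contains $\operatorname{Ran}\Omega_\alpha$.

Use the spaces $\mathcal M'_C$ for the moment in the definition of $\mathcal H_a$. Induction on $N$, the chain rule and (10.1) show that all $\Omega_a$ exist and that their ranges span $L^2(M^N)$.

These ranges are orthogonal. If two different arrangements have the same underlying partition, they have the same $H_a$ and orthogonal spaces $\mathcal H_a$. Otherwise some pair of particles is together in one partition and apart in the other. Under the first evolution their distance stays bounded in probability. Under the second it tends to infinity in probability by (10.2), because at least one of the two belongs to a moving cluster. So the two evolutions are asymptotically orthogonal.

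The same argument shows that $\mathcal M_{\mathsf N}$ is orthogonal to $\operatorname{Ran}\Omega_a$ whenever $a$ has at least two nonempty parts. The two remaining ranges are $\mathcal H_{pp}(H)$ and $\mathcal M'_{\mathsf N}$. Hence $\mathcal M_{\mathsf N}=\mathcal M'_{\mathsf N}$, and likewise for every cluster. This proves Theorem 1.2 and completes the proof of Theorem 1.1. ∎
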